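\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sph}{S^{n-1}}
\newcommand{\pp}{\mathbf P}
\newcommand{\tr}{\mathbf T}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\cn}{\mathcal N}
\newcommand{\cc}{\mathcal C}
\newcommand{\cl}{\mathcal L}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\lng}{\langle}
\newcommand{\rng}{\rangle}

\begin{document}

\title[The sharp Sobolev condition for a maximal dyadic sum operator]
{The sharp Sobolev condition for a maximal dyadic sum operator on $\mathbb R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Pramanik and Terwilleger proved a weak $L^2$ estimate for a maximal dyadic sum
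operator on $\rn$, $n>1$, built from a smooth multiplier that is homogeneous of
degree zero. We determine how much Sobolev regularity the multiplier needs. The
estimate holds for every multiplier in $H^s(\sph)$ if and only if
$s>\frac n2-\frac14$, and it then holds in the strong form. On $L^p$,
$2\le p<\infty$, the necessary and sufficient condition is
$s>\frac n2-\min(\frac14,\frac2p)$. As an application we obtain the same sharp
conditions in Sj\"olin's theorem on maximally modulated singular integrals. The
kernels covered need not be functions away from the origin.
\end{abstract}
\maketitle

\section{Introduction}

Carleson's theorem \cite{Ca} rests on a weak $L^2$ bound for the maximal
modulation of the Hilbert transform. Other proofs were found by C.~Fefferman
\cite{F2} and by Lacey and Thiele \cite{LT}. Sj\"olin \cite{Sj} proved the
analogous bound in $\rn$ for
\[
\cc_m f(x)=\sup_{\zeta\in\rn}\Big|\int_{\rn} m(\xi-\zeta)\wh f(\xi)
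e^{2\pi i x\cdot\xi}\,d\xi\Big|,
\]
where $m$ is homogeneous of degree zero and smooth on the sphere. Pramanik and
Terwilleger \cite{PT} derived Sj\"olin's bound from a weak $L^2$ estimate for a
maximal dyadic sum, and Grafakos, Tao and Terwilleger \cite{GTT} obtained $L^p$
bounds for that sum when $m=1$. Some regularity of $m$ is needed even on $L^2$:
Fefferman \cite{F1} showed that $\cc_m$ is unbounded for
$m=\operatorname{sgn}(\xi_1\xi_2)$.

The smoothness assumption has been weakened several times. Roos \cite{Ro}
treated multipliers with finitely many derivatives, also for anisotropic
dilations. Zorin-Kranich \cite{ZK}, building on work of Lie \cite{Lie}, treated
H\"older continuous kernels and polynomial phases; see also \cite{BDJST,FK}.
Becker \cite{Be} showed that, in certain estimates on the torus, the Lipschitz
constant of the kernel enters only through a squared logarithm. Odd homogeneous
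kernels that are integrable on the sphere can be handled by the method of
rotations. In all these results the kernel is a locally integrable function
away from the origin. Now $m\in H^s(\sph)$ corresponds to a kernel whose angular
part lies in $H^{s-n/2}(\sph)$. So none of them covers the space $H^s$ for any
$s$ below the H\"ormander exponent $n/2$.

The main result of this paper is that the true threshold on $L^2$ is
$\frac n2-\frac14$, both for the dyadic sum and for $\cc_m$. The estimate holds
above this exponent and fails at it. We also find the threshold on $L^p$ for
every $p>2$. For $1<p<2$ we prove that $s>\frac n2-\frac1{2p'}$ is sufficient,
but we do not know the sharp exponent in that range.

The gain of a quarter of a derivative comes from a $TT^*$ argument in the plane,
in the tradition of Stein and Wainger \cite{SW}. The phase that arises has a
fold, which we avoid by separating positive from negative angular frequencies.
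We then sum over scales with a logarithmic loss. This step is in the spirit of
\cite{Be}, with the difference that we never take the absolute value of the
kernel. It uses exponential estimates on trees followed by a union bound over
the tops, a device that goes back to Carleson and Hunt \cite{Ca,Hu} and was used
recently by Fragkos and Krause \cite{FK}. The counterexample, like Fefferman's,
is a function whose translates resemble its modulations. In place of his
quadratic phase we use a theta function, that is, a lattice sum of Gaussian
coherent states (see \cite{Fo} for background).

Section 2 fixes the notation and states the main theorem. Section 3 lists three
lemmas and deduces the positive part of the theorem from them. Sections 4--7
contain their proofs. Section 8 gives the application to $\cc_m$, and Section 9
proves sharpness.

\section{Main Theorem}

Let $n\ge2$ and $e(t)=e^{2\pi it}$. We write
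$\wh f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$ and denote by $a(D)$ the Fourier
multiplier operator with symbol $a$. The uncentered Hardy--Littlewood maximal
operator over cubes is $M$, and $M_qf=(M|f|^q)^{1/q}$. A function on $\sph$ is
identified with its extension of degree zero. If $m=\sum_d Y_d$ is its expansion
in spherical harmonics, then $\|m\|_{H^s}^2=\sum_d(1+d)^{2s}\|Y_d\|_2^2$. Implicit
constants may depend on $n$, on the exponents involved, and on fixed bump
functions.

Dyadic cubes are products of intervals $[k2^j,(k+1)2^j)$. A cube $I$ has center
$c(I)$ and side length $\ell(I)$. A \emph{tile} is a product $P=I_P\times\om_P$
of dyadic cubes with $|I_P||\om_P|=1$, and it has \emph{scale} $j$ if
$\ell(I_P)=2^j$. The children of a dyadic cube $\om$ are numbered
$\om_{(1)},\dots,\om_{(2^n)}$ in the lexicographical order of their centers, so
that $\om_{(1)}$ contains the lowest corner of $\om$. We fix
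$r\in\{2,\dots,2^n\}$. As in \cite{PT}, we fix a Schwartz function $\phi$ with
$\wh\phi\ge0$ supported in $[-\frac1{10},\frac1{10}]^n$ and equal to $1$ on
$[-\frac9{100},\frac9{100}]^n$, and we put
\[
\phi_P(x)=|I_P|^{-1/2}\phi\Big(\frac{x-c(I_P)}{\ell(I_P)}\Big)
e\big(c(\om_{P(1)})\cdot x\big),\qquad \psi_P^\zeta=m(D-\zeta)\phi_P .
\]
The dyadic sum of \cite{PT} and its maximal operator are
\[
B_\zeta f=\sum_P\lng f,\phi_P\rng\,\psi_P^\zeta\,1_{\om_{P(r)}}(\zeta),
\qquad B^*_mf=\sup_{\zeta\in\rn}|B_\zeta f| .
\]
Set
\[
\sigma(p)=\min\Big\{\frac1{2p'},\,\frac14,\,\frac2p\Big\},\qquad
s(p)=\frac n2-\sigma(p).
\]
Thus $s(p)=\frac n2-\frac14$ for $2\le p\le8$. Since $s(p)>\frac{n-1}2$, the
elements of $H^{s(p)}(\sph)$ are continuous.

\begin{theorem}\label{thm1}
Let $n\ge2$, $r\in\{2,\dots,2^n\}$ and $1<p<\infty$.
\begin{enumerate}
\item[(a)] If $s>s(p)$, then for all $m\in H^s(\sph)$ and all Schwartz
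functions $f$,
\[
\|B_m^*f\|_{L^p(\rn)}\le C\,\|m\|_{H^s(\sph)}\|f\|_{L^p(\rn)} .
\]
\item[(b)] If $p\ge2$, there is $m\in H^{s(p)}(\sph)$ such that $B^*_m$ is not
of weak type $(p,p)$.
\end{enumerate}
\end{theorem}

Theorem 1 of \cite{PT} is the weak form of (a) for $p=2$ and $m\in C^\infty$.

It is useful to view $B_\zeta$ as a multiplier operator. Let $\om_j(\zeta)$ be
the dyadic cube of side $2^{-j}$ containing $\zeta$, and put
\[
a_j^\zeta(\xi)=1_{\om_j(\zeta)_{(r)}}(\zeta)\,
\wh\phi\big(2^j(\xi-c(\om_j(\zeta)_{(1)}))\big)^2,\qquad
\Delta_j^\zeta=m(D-\zeta)\,a_j^\zeta(D).
\]
Expansion in Fourier series on a cube of side $2^{-j}$ shows that the tiles of
scale $j$ contribute exactly $\Delta_j^\zeta f$. Hence
$B_\zeta=\sum_j\Delta_j^\zeta$. For fixed $\zeta$, the $a_j^\zeta$ are uniformly
smooth bumps with disjoint supports, lying in annuli $|\xi-\zeta|\approx2^{-j}$.
In particular $B_m^*f\lesssim\|m\|_\infty\|\wh f\|_1$. For continuous $m$, the
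quantity $B_\zeta f(x)$ is continuous as the coordinates of $\zeta$ decrease to
their limits, so the supremum may be taken over a countable set.

Let $m$ be smooth, let $\nu=\nu(n)$ be a large integer, and write
$\|m\|=\|m\|_{C^\nu(\sph)}$ and $\chi_I(x)=(1+|x-c(I)|/\ell(I))^{-10n}$. If $P$
has scale $j$ and $\zeta,\zeta'\in\om_{P(r)}$, integration by parts gives
\begin{equation}\label{psi}
|\psi_P^\zeta|\lesssim\|m\|\,|I_P|^{-1/2}\chi_{I_P},\qquad
|\psi_P^\zeta-\psi_P^{\zeta'}|\lesssim2^j|\zeta-\zeta'|\,\|m\|\,
|I_P|^{-1/2}\chi_{I_P}.
\end{equation}
Similarly, the kernel of $\Delta_j^\zeta$ is $e(\zeta\cdot y)k_j^\zeta(y)$, where
\begin{equation}\label{ker}
|k_j^\zeta(y)|+2^j|\nabla k_j^\zeta(y)|\lesssim\|m\|\,2^{-jn}(1+2^{-j}|y|)^{-10n}.
\end{equation}
Finally, if $m$ is smooth and has mean zero, then it is the Fourier transform of
$\mathrm{p.v.}\,\Omega(y/|y|)|y|^{-n}$ for a smooth $\Omega$ of mean zero. The
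component of $m$ of degree $d$ is that of $\Omega$ multiplied by a number of
modulus $\approx d^{-n/2}$ \cite[Chapter III, \S3]{St}. Therefore
\begin{equation}\label{mOm}
\|\Omega\|_{H^{-\sigma}}\approx\|m\|_{H^{n/2-\sigma}} .
\end{equation}

\section{Main Argument}

In Sections 3--6 we keep only the scales $|j|\le J$ in $B_\zeta$, and we set
$\Delta_j^\zeta=0$ for other $j$. No estimate will depend on $J$, so Fatou's
lemma removes this restriction for Schwartz functions $f$. Define the maximal
function of the single scales by
\[
\cg_mf=\sup_{j,\zeta}|\Delta_j^\zeta f| .
\]
We need three lemmas. In each of them $m$ is smooth and $1<p<\infty$. The letter
$F$ denotes a set of finite measure.

\begin{lemma}\label{lem1}
For all $\alpha>0$ we have
$|\{B_m^*1_F>\alpha\}|\lesssim\|m\|^p\alpha^{-p}|F|$.
\end{lemma}

\begin{lemma}\label{lem2}
Let $q=\min(p,2)$ and $\Lambda\ge2$. Suppose that
\[
\|m\|\le\Lambda,\qquad\|\cg_m\|_{L^p\to L^p}\le1,\qquad
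\|m(D)\|_{L^q\to L^q}\le1 .
\]
Then $|\{B_m^*1_F>\alpha\}|\lesssim(\log\Lambda)^{2p}\alpha^{-p}|F|$ for all
$\alpha>0$.
\end{lemma}

\begin{lemma}\label{lem3}
Let $m$ have mean zero, and let $\Omega$ be the angular part of its kernel. If
$0<\sigma<\sigma(p)$ and $L\ge1$, then
\[
\|\cg_m\|_{L^p\to L^p}\lesssim L\|\Omega\|_{H^{-\sigma}}+2^{-L}\|\Omega\|_{C^1}.
\]
\end{lemma}

Let us deduce Theorem \ref{thm1}(a). Choose $0<\sigma<\sigma(p)$ with
$s>\frac n2-\sigma$. Write $m=\sum_{k\ge0}m_k$, where $m_0$ is constant and $m_k$
collects the spherical harmonics of degree $2^{k-1}\le d<2^k$. The series
converges uniformly, so $B^*_mf\le\sum_kB^*_{m_k}f$. For $k\ge1$ let $\Omega_k$
correspond to $m_k$, and put
\[
A_k=2^{-k\sigma}\|\Omega_k\|_2\lesssim2^{k(n/2-\sigma-s)}\|m\|_{H^s}.
\]
By Sobolev embedding, $\|m_k\|+\|\Omega_k\|_{C^1}\lesssim2^{Ck}A_k$. Lemma
\ref{lem3} with $L=Ck$ then gives $\|\cg_{m_k}\|_{L^p\to L^p}\lesssim kA_k$.

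Next, Bernstein's inequality on the sphere yields
\[
\|m_k(D)\|_{L^2\to L^2}=\|m_k\|_\infty\lesssim2^{k(n-1)/2}\|m_k\|_2
\approx2^{-k/2}\|\Omega_k\|_2 .
\]
By the theorem of Calder\'on and Zygmund \cite{CZ},
$\|m_k(D)\|_{L^t\to L^t}\lesssim\|\Omega_k\|_2$ for every $1<t<\infty$. If $p<2$,
interpolation gives the factor $2^{-k\gamma}$ on $L^p$ for any $\gamma<1/p'$. In
all cases, therefore, $\|m_k(D)\|_{L^q\to L^q}\lesssim A_k$.

We apply Lemma \ref{lem2} to $m_k/(CkA_k)$ with $\Lambda=2^{Ck}$. It shows that
$B^*_{m_k}$ is of restricted weak type $(p,p)$ with constant $O(k^3A_k)$. The
condition $\sigma<\sigma(p)$ is open in $p$, so interpolation gives
$\|B^*_{m_k}\|_{L^p\to L^p}\lesssim k^3A_k$. These bounds are summable in $k$.
The term $m_0$ is covered by Lemma \ref{lem1} and interpolation. This proves
part (a). Part (b) is proved in Section 9.

\section{Proof of Lemma 1}

We recall the results that we take from \cite{PT} and \cite{GTT}. For tiles, write
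$P<P'$ if $I_P\subset I_{P'}$ and $\om_{P'}\subset\om_P$. A \emph{tree} $\tr$
with \emph{top} $I_\tr\times\om_\tr$ is a finite set of tiles, all of which are
$<$ the top. It is an \emph{$r$-tree} if $\om_{\tr(r)}\subset\om_{P(r)}$ for all
$P\in\tr$. The \emph{energy} of a finite set of tiles $\pp$ is
\[
\ce(f,\pp)=\sup_{\tr\subset\pp}\Big(|I_\tr|^{-1}\sum_{P\in\tr}
|\lng f,\phi_P\rng|^2\Big)^{1/2},
\]
the supremum being over $r$-trees. In particular
$|\lng f,\phi_P\rng|\le\ce(f,\pp)|I_P|^{1/2}$ for $P\in\pp$. Let $f\in L^2$,
$\beta>0$, and let $\pp$ be finite.

\begin{enumerate}
\item[(E1)] There is a partition $\pp=\pp'\cup\pp''$ such that
$\ce(f,\pp')\le\beta$ and $\pp''$ is a union of trees $\tr$ with
$\sum_\tr|I_\tr|\lesssim\beta^{-2}\|f\|_2^2$. This is \cite[Lemma 2]{PT},
iterated.

\item[(E2)] If $\|f\|_2=1$, $\ce(f,\pp)\le\beta$, $|E|\le1$, and
$N:\rn\to\rn$ is measurable, then
\[
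\sum_{P\in\pp}\Big|\lng f,\phi_P\rng
\int_{E\cap N^{-1}[\om_{P(r)}]}\psi_P^{N(x)}(x)\,dx\Big|
\lesssim\|m\|\,\beta\log(2+1/\beta).
\]

\item[(E3)] If no $P\in\pp$ has $I_P\subset\{M1_F>\beta\}$, then
$\ce(1_F,\pp)\lesssim\beta$. This is \cite[Lemma 1]{GTT}, rescaled.
\end{enumerate}

To obtain (E2), recall that \cite[Section 3]{PT} splits $\pp$ into sets $\pp_j$.
Each $\pp_j$ is a union of trees with $\sum|I_\tr|\lesssim2^{-2jn}$, of energy
$O(2^{jn})$ and of mass $O(\min(1,2^{2jn}))$. The tree inequality
\cite[Lemma 3]{PT} bounds the contribution of a tree by a constant times the
product of $|I_\tr|$, its energy and its mass. The total is thus at most a
multiple of
\[
\sum_j\min(\beta,2^{jn})\min(1,2^{-2jn})\lesssim\beta\log(2+1/\beta).
\]
The best constant in the tree inequality is a finite supremum of continuous
seminorms of $m\in C^\infty(\sph)$. By the uniform boundedness principle it is
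$O(\|m\|)$ if $\nu$ is large enough.

Let $B^\pp_\zeta$ be the part of $B_\zeta$ coming from $\pp$, and let
$B^{\pp,*}f=\sup_\zeta|B^\pp_\zeta f|$. Suppose that $\ce(f,\pp)\le\beta$. After
a dyadic dilation, (E2) gives, for any $E$ of finite positive measure,
\[
\Big|\int_EB^\pp_{N(x)}f(x)\,dx\Big|\lesssim\|m\|\,\beta|E|
\log\Big(2+\frac{\|f\|_2}{\beta|E|^{1/2}}\Big).
\]
We apply this to the parts of a level set on which $B^\pp_Nf$ lies in a fixed
quadrant. The result is that, for a suitable constant $C$ and all $\Theta\ge1$,
\begin{equation}\label{low}
|\{B^{\pp,*}f>C\|m\|\beta\Theta\}|\lesssim e^{-\Theta}\beta^{-2}\|f\|_2^2 .
\end{equation}

We shall reduce to finite sets of tiles as follows. By monotone convergence we
may restrict $\zeta$ to a finite set. Then only finitely many cubes $\om_P$
occur, and the corresponding coefficients $\lng f,\phi_P\rng$ are square
summable. By \eqref{psi} and the Cauchy--Schwarz inequality, we can choose a
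finite $\pp$ so that the sum of the absolute values of all omitted terms is as
small as we wish, uniformly in $x$.

It therefore suffices to prove Lemma \ref{lem1} for $B^{\pp,*}$, with $\|m\|=1$.
Since $M1_F\le1$, (E3) and \eqref{low} give
\begin{equation}\label{big}
|\{B^{\pp,*}1_F>C\Theta\}|\lesssim e^{-\Theta}|F|,\qquad\Theta\ge1 .
\end{equation}
Now let $0<\beta\le1$ and $U=\{M1_F>\beta\}$. Let $U^*$ be the union of the cubes
$3Q$, where $Q$ runs over the maximal dyadic cubes in $U$. Then
$|U^*|\lesssim|F|/\beta$. By (E3) and \eqref{low}, the tiles with
$I_P\not\subset U$ contribute $O(\beta\log(e/\beta))$ outside a set of measure
$O(|F|/\beta)$.

For $x\notin U^*$ we have $M1_F(x)\le\beta$, and hence
\[
|\lng1_F,\phi_P\rng|\lesssim\beta|I_P|^{1/2}\big(1+|x-c(I_P)|/\ell(I_P)\big)^n .
\]
Given $\zeta$, each cube $I$ occurs in at most one term of $B_\zeta$. So the
tiles with $I_P\subset U$ contribute
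$O(\beta\sum_{I\subset U}\chi_I(x)^{9/10})$. Moreover,
\[
\int_{\rn\setminus U^*}\sum_{I\subset U}\chi_I^{9/10}\lesssim
\sum_Q\sum_{I\subset Q}|I|\Big(\frac{\ell(I)}{\ell(Q)}\Big)^{8n}
\lesssim|U|\lesssim\frac{|F|}\beta .
\]
Altogether, $|\{B^{\pp,*}1_F>C\beta\log(e/\beta)\}|\lesssim|F|/\beta$. Together
with \eqref{big}, this proves Lemma \ref{lem1} for every $1<p<\infty$.

\section{Proof of Lemma 2}

Let $f=1_F$. Lemma \ref{lem1}, used with the exponents $2p$ and $(1+p)/2$, gives
the desired bound unless $\Lambda^{-C_1}\le\alpha\le\Lambda^2$, where
$C_1=C_1(p)$. Fix $\alpha$ in this range, and put
\[
L=\lceil C_2\log\Lambda\rceil,\qquad R=2^{L/(2n)},\qquad
G=\{\cg_mf\le\alpha\}\cap\{M_qf\le\alpha\}.
\]
Here $C_2=C_2(n,p)$ is large. In particular $R\ge2$ and $\Lambda2^{-L}\le\alpha$.
The hypothesis on $\cg_m$ and the inequality $q\le p$ imply
$|\rn\setminus G|\lesssim\alpha^{-p}|F|$. It suffices to show that
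$B^*_mf\lesssim L^2\alpha$ on $G$, outside a set of measure
$O(\alpha^{-p}|F|)$.

We first treat a single frequency.

\begin{lemma}\label{lem4}
Fix $\xi\in\rn$. For a dyadic cube $Q$ of side $2^i$, let
\[
V_Q(x)=\sup_b\Big|\sum_{b<j\le i}\Delta_j^\xi f(x)\Big| .
\]
Then $|\{x\in Q\cap G:V_Q(x)>CkL\alpha\}|\le2^{-k}|Q|$ for all integers $k\ge1$.
\end{lemma}

\begin{proof}
We will find disjoint dyadic cubes $Q'\subset Q$, of total measure at most
$|Q|/2$, such that
\begin{equation}\label{iter}
V_Q\le CL\alpha+\sum_{Q'}1_{Q'}V_{Q'}\qquad\text{a.e.\ on }Q\cap G .
\end{equation}
The lemma then follows by iteration. We may assume that $Q$ meets $G$.

Put $u_j(x)=e(-\xi\cdot x)\Delta_j^\xi f(x)$ and
$W=\sup_b|\sum_{b<j\le i-L}u_j|$. By \eqref{ker}, the part of $f$ outside $3Q$
contributes $O(\Lambda2^{-L})=O(\alpha)$ to $W$ on $Q$. For the other part, let
$h=m(D-\xi)(f1_{3Q})$. Since $Q$ meets $G$, we have
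$\|h\|_q\lesssim\alpha|Q|^{1/q}$. The maximal partial sums of the smooth
Littlewood--Paley series $\sum_ja_j^\xi(D)h$ are bounded on $L^q$, by Mikhlin's
theorem and Cotlar's inequality. Hence, for a suitable $C_3$, the set
$Z=\{x\in Q:W(x)>C_3\alpha\}$ has measure at most $2^{-n-2}|Q|$.

Let the $Q'$ be the maximal dyadic subcubes of $Q$ in which $Z$ has density
greater than $2^{-n-1}$. They cover almost all of $Z$ and have total measure at
most $|Q|/2$. In each of them $Z$ has density at most $1/2$. For almost every
$x\in Q\cap G$ outside these cubes, $V_Q(x)\le(C_3+L)\alpha$.

Now let $x\in Q'\cap G$, where $\ell(Q')=2^{i'}$, and choose
$x'\in Q'\setminus Z$. Consider a sum over $b<j\le i$. The scales $j\le i'$
contribute at most $V_{Q'}(x)$. Of the others, those with $j\le i'+L$ or $j>i-L$
contribute at most $2L\cg_mf(x)\le2L\alpha$. For the remaining scales we use
$|u_j(x)-u_j(x')|\lesssim\Lambda2^{i'-j}$, which follows from \eqref{ker}. Their
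contribution is at most $W(x')+C\Lambda2^{-L}\lesssim\alpha$. This proves
\eqref{iter}.
\end{proof}

As in Section 4, we restrict $\zeta$ to a finite set and choose a finite set of
tiles $\pp$ so that the omitted terms have absolute sum at most $\alpha$. We
apply (E1) with $\beta=\alpha/\Lambda$. This gives $\pp=\pp'\cup\pp''$, where the
trees $\tr$ that make up $\pp''$ satisfy
\[
\sum_\tr|I_\tr|\lesssim\Lambda^2\alpha^{-2}|F| .
\]
Given $x$ and $\zeta$, let $b$ be the largest $j\in[-J,J]$ such that
\begin{equation}\label{defb}
x\in RI_\tr\quad\text{and}\quad\om_\tr\subset\om_j(\zeta)
\qquad\text{for one of these trees }\tr .
\end{equation}
If there is no such $j$, let $b=-J-1$. Up to an error of at most $\alpha$, we have
\[
B_\zeta f(x)=\sum_{j\le b}\Delta_j^\zeta f(x)+S'+S'',
\]
where $S'$ and $S''$ are the contributions of the tiles of scale greater than $b$
in $\pp'$ and $\pp''$, respectively.

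\smallskip
\emph{The sum $S''$.} If a tile $P\in\tr$ contributes to $S''$, then
$\om_\tr\subset\om_P=\om_j(\zeta)$ with $j>b$. Hence $x\notin RI_\tr$. A tile of
$\tr$ is determined by $I_P$, and $|\lng f,\phi_P\rng|\lesssim|I_P|^{1/2}$.
Therefore $|S''|\lesssim H(x)$, where
\[
H=\Lambda\sum_\tr1_{\rn\setminus RI_\tr}\sum_{I\subset I_\tr}\chi_I,\qquad
\|H\|_1\lesssim\Lambda R^{-9n}\sum_\tr|I_\tr| .
\]

\smallskip
\emph{The sum $S'$.} Let $\zeta'$ be the lowest corner of $\om_{b+1}(\zeta)$. For
a tile $P$ of scale $j\le b$, we have $\zeta'\in\om_{P(r)}$ if and only if
$\zeta\in\om_{P(r)}$. For a tile of scale $j>b$ we never have
$\zeta'\in\om_{P(r)}$, because $\zeta'\in\om_P$ forces $\zeta'\in\om_{P(1)}$.
Thus \eqref{psi} and the energy bound give
\[
\big|S'-B^{\pp'}_\zeta f(x)+B^{\pp'}_{\zeta'}f(x)\big|\lesssim
\sum_{j\le b}\Lambda\beta2^{j-b}\lesssim\alpha .
\]
By \eqref{low} with $\Theta=L$, it follows that $|S'|\lesssim L\alpha$ for all
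$\zeta$, outside a set of measure $O(e^{-L}\Lambda^2\alpha^{-2}|F|)$.

\smallskip
\emph{The scales $j\le b$.} We may assume that $b\ge-J$. Let $\tr$ satisfy
\eqref{defb} with $j=b$, and let $\xi=c(\om_\tr)$. Then $2^b\le\ell(I_\tr)$, and
both $\zeta$ and $\xi$ lie in $\om_b(\zeta)$. For $j<b$ the same tiles therefore
occur in $\Delta_j^\zeta$ and $\Delta_j^\xi$, and \eqref{psi} gives
$|\Delta_j^\zeta f-\Delta_j^\xi f|\lesssim\Lambda2^{j-b}$. We use this for
$j\le b-L$, and we use $\cg_mf$ for the last $L$ scales. For $x\in G$ this gives
\[
\Big|\sum_{j\le b}\Delta_j^\zeta f(x)\Big|\le L\alpha+C\Lambda2^{-L}+2V_Q(x).
\]
Here $V_Q$ is formed with the frequency $c(\om_\tr)$, and $Q$ is the dyadic cube
of side $\ell(I_\tr)$ that contains $x$. For each tree only $O(R^n)$ such cubes
meet $RI_\tr$. By Lemma \ref{lem4} with $k=L$, the right side is $O(L^2\alpha)$
outside a set of measure $O(2^{-L}R^n\sum_\tr|I_\tr|)$.

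\smallskip
We also discard the set $\{H>\alpha\}$. None of the discarded sets depends on
$\zeta$, and their total measure is at most a multiple of
\[
\big(\Lambda\alpha^{-1}R^{-9n}+e^{-L}+2^{-L/2}\big)\Lambda^2\alpha^{-2}|F| .
\]
Since $\Lambda^{-C_1}\le\alpha\le\Lambda^2$, this is $O(\alpha^{-p}|F|)$ when
$C_2$ is large enough. Lemma \ref{lem2} follows.

\section{Proof of Lemma 3}

For $K\in L^1(\R^d)$ write $K_j=2^{-jd}K(2^{-j}\cdot)$, and put
\[
\cn_Kf(x)=\sup_{j\in\Z,\ \zeta\in\R^d}\Big|\int K_j(y)e(\zeta\cdot y)f(x-y)\,dy\Big|,
\qquad\|K\|_{(p)}=\|\cn_K\|_{L^p\to L^p}.
\]
The quantity $\|K\|_{(p)}$ is subadditive. It is unchanged if $K$ is replaced by
$\overline K$, or by $|\det A|\,K\circ A$ with $A$ linear and invertible. By
Fourier inversion,
\begin{equation}\label{amp}
\|aK\|_{(p)}\le\|\wh a\|_1\|K\|_{(p)},\qquad a\in C_c^\infty(\R^d).
\end{equation}

We begin in the plane. Fix $\psi\in C_c^\infty((\frac18,4))$ equal to $1$ on
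$[\frac14,2]$. For a function $w$ on $\R$, define
\[
K[w](y)=w(y_2/y_1)\,\psi(y_1)/y_1,
\]
so that $\int K[w]g=\iint w(u)\psi(t)g(t,tu)\,du\,dt$. The one-dimensional maximal
theorem in the directions $(1,u)$ gives
\begin{equation}\label{triv}
\|K[w]\|_{(p)}\lesssim\|w\|_1,\qquad1<p\le\infty .
\end{equation}
Fix $\vartheta$ with $\wh\vartheta\in C_c^\infty((\frac18,1))$ and
$\wh\vartheta=1$ on $[\frac14,\frac12]$. We first treat functions $w$ that do not
concentrate on short intervals.

\begin{lemma}\label{lem5}
Let $\la\ge1$ be an integer and $w(u)=\sum_{0\le k<\la}c_k\vartheta(\la u-k)$.
Suppose that $\sum_{k\in S}|c_k|^2\le(\la\,\#S)^{1/2}$ for every interval of
integers $S$. Then for $2<p<8$ and $\ve>0$,
\[
\|K[w]\|_{(p)}\lesssim\la^{-1/4+\ve}.
\]
\end{lemma}

\begin{proof}
The function $\wh w$ is supported in $[\la/8,\la]$. For all intervals $I$,
\begin{equation}\label{w}
\|w\|_\infty\lesssim\la^{1/4},\qquad\|w'\|_\infty\lesssim\la^{5/4},\qquad
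\int_I|w|^2\lesssim|I|^{1/2}.
\end{equation}
The first two bounds hold because $|c_k|\le\la^{1/4}$. The third follows from the
first if $|I|\le1/\la$. Otherwise we use
$|w(u)|^2\lesssim\sum_k|c_k|^2|\vartheta(\la u-k)|$ and group the indices into
blocks of length about $\la|I|$. We also have $\|w\|_2\lesssim1$.

Let $\chi_0\in C_c^\infty((-2,3))$ equal $1$ on $[-1,2]$. Then
$\|(1-\chi_0)w\|_1\lesssim\la^{-10}$, so by \eqref{triv} it suffices to treat
$K=K[\chi_0w]$. We note that
\begin{equation}\label{Khat}
\|\wh K\|_\infty\lesssim\la^{-3/4}.
\end{equation}
Indeed, $\wh K(\xi)=\iint(\chi_0w)(u)\psi(t)e(-t(\xi_1+u\xi_2))\,du\,dt$. If
$|\xi_2|\ge\la/32$, integrating first in $t$ gives the bound
$O(\|w\|_\infty/|\xi_2|)$. If $|\xi_2|<\la/32$, then $\wh w(t\xi_2)=0$ on the
support of $\psi$, and integrating first in $u$ gives $O(\la^{-10})$.

The main point is the following estimate, which is proved in the next section.

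\begin{claim}\label{claim}
For all $h\in\R^2\setminus\{0\}$, $\eta\in\R^2$ and $\ve>0$,
\[
\Big|\int K(y)\overline{K(y-h)}\,e(\eta\cdot y)\,dy\Big|
\lesssim\la^{\ve}(\la|h|)^{-1/2}.
\]
\end{claim}

We linearize $\cn_K$ as
\[
Tf(x)=\int K_{j(x)}(x-y)e(-\zeta(x)\cdot y)f(y)\,dy,
\]
where $j(\cdot)$ and $\zeta(\cdot)$ are measurable with finite range. At the cost
of a factor $O(\log2\la)$, we may assume that any two distinct values of $j(x)$
differ by at least $3\log_2\la$. Let $\mathcal K(x,x')$ be the kernel of $TT^*$.
If $j(x')\le j(x)$ and $t=2^{j(x)}$, then
\begin{equation}\label{TT}
|\mathcal K(x,x')|\lesssim\la^{-1/2+\ve}\,t^{-2}
\Big(\frac{|x-x'|}t\Big)^{-1/2}1_{\{|x-x'|\le C_4t\}} .
\end{equation}
To see this, rescale so that $t=1$. For $j(x')=0$ the estimate is Claim
\ref{claim}. For $j(x')<0$, replace $K(x-y)$ by $K(x-x')$ in the integral that
defines $\mathcal K$. By \eqref{w} and \eqref{Khat},
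\[
|\mathcal K(x,x')|\lesssim\|K\|_\infty\|\wh K\|_\infty
+\la^{-3}\|\nabla K\|_\infty\|K\|_1\lesssim\la^{-1/2}.
\]

Let $|g|\le1_E$ with $|E|<\infty$. Let $B_x$ be the disc with center $x$ and
radius $C_4 2^{j(x)}$, where $C_4$ is so large that $K_{j(x)}(x-\cdot)$ is
supported in $B_x$. For $l\ge0$ put
\[
E_l=\{x\in E:2^{-l-1}<|E\cap B_x|/|B_x|\le2^{-l}\}.
\]
For $x\in E_l$, the integral over $x'\in E$ of the right side of \eqref{TT} is
$O(\la^{-1/2+\ve}2^{-3l/4})$. By the symmetry of $|\mathcal K|$,
\[
\|T^*(g1_{E_l})\|_2^2\lesssim\la^{-1/2+\ve}2^{-3l/4}|E| .
\]
The function $T^*(g1_{E_l})$ is supported in $\{M1_E\gtrsim2^{-l}\}$, a set of
measure $O(2^l|E|)$. H\"older's inequality now gives, for $p\ge2$,
\[
\|T^*(g1_{E_l})\|_{p'}\lesssim\la^{-1/4+\ve}\,2^{l(1/8-1/p)}|E|^{1/p'} .
\]
This is summable in $l$ when $p<8$. Thus $\cn_K$ is of weak type $(p,p)$ for
$2\le p<8$ with the stated bound, and interpolation finishes the proof.
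\end{proof}

Next we use linear changes of variables to remove the hypothesis on the
coefficients. Fix $\chi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ on
$[-\frac14,\frac14]$.

\begin{lemma}\label{lem6}
Let $\la\ge1$ be an integer, and let $w\in L^2(\R)$ have Fourier transform
supported in $[\la,2\la]$ or in $[-2\la,-\la]$. If $1<p<\infty$ and
$0<\sigma<\sigma(p)$, then
\[
\|K[\chi w]\|_{(p)}\lesssim\la^{-\sigma}\|w\|_2 .
\]
\end{lemma}

\begin{proof}
By conjugation we may assume that the frequencies are positive. By \eqref{triv}
we have the bound $O(\|w\|_2)$ for all $1<p\le\infty$. Interpolating with
exponents close to $1$ and with $p=\infty$, we see that it suffices to prove the
bound $\la^{-1/4+\ve}\|w\|_2$ for $2<p<8$.

By the sampling theorem, $w(u)=\sum_kc_k\vartheta(4\la u-k)$ with
$\sum_k|c_k|^2=4\la\|w\|_2^2$. The terms with $|k|>4\la$ contribute
$O(\la^{-10}\|w\|_2)$ to $\|\chi w\|_1$, so we may drop them by \eqref{triv}. We
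may then drop the factor $\chi$ by \eqref{amp}.

Choose an interval of integers $S_1\subset[-4\la,4\la]$ that maximizes
$(\#S)^{-1/2}\sum_{k\in S}|c_k|^2$. Let $w_1$ be the corresponding part of $w$.
Replace the coefficients in $S_1$ by zero, and repeat until nothing is left. We
obtain a finite decomposition $w=\sum_iw_i$. Let $\la_i=\#S_i$, let $\mu_i$ be the
sum of the squared moduli of the coefficients of $w_i$, and let
$\rho_i=\sum_{l\ge i}\mu_l$. Comparing $S_i$ with the whole range of indices gives
\begin{equation}\label{greedy}
\la_i^{-1/2}\mu_i\gtrsim\la^{-1/2}\rho_i .
\end{equation}
Comparing $S_i$ with its subintervals shows that
\[
w_i(u)=(\mu_i/\la_i)^{1/2}\,\widetilde w_i\big(4\la(u-u_i)/\la_i\big),
\qquad u_i=\frac{\min S_i}{4\la},
\]
where $\widetilde w_i$ satisfies the hypothesis of Lemma \ref{lem5} with $\la_i$
in place of $\la$. The affine change of $u=y_2/y_1$ is induced by a linear map of
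the plane that preserves $y_1$. Hence
\[
\|K[w_i]\|_{(p)}=\frac{\la_i}{4\la}\Big(\frac{\mu_i}{\la_i}\Big)^{1/2}
\|K[\widetilde w_i]\|_{(p)}\lesssim\la^{-1+\ve}\la_i^{1/4}\mu_i^{1/2}
\lesssim\la^{-3/4+\ve}\frac{\mu_i}{\rho_i^{1/2}},
\]
where the last step uses \eqref{greedy}. Since $\mu_i=\rho_i-\rho_{i+1}$, we have
$\sum_i\mu_i\rho_i^{-1/2}\le2\rho_1^{1/2}\lesssim\la^{1/2}\|w\|_2$. The lemma
follows.
\end{proof}

We return to $\rn$. Choose $\rho\in C_c^\infty((\frac12,2))$ with
$\sum_i\rho(2^{-i}t)=1$ for $t>0$, and let
$K(y)=\Omega(y/|y|)|y|^{-n}\rho(|y|)$. We show that
\begin{equation}\label{ndim}
\|K\|_{(p)}\lesssim\|\Omega\|_{H^{-\sigma}},\qquad0<\sigma<\sigma(p).
\end{equation}
No cancellation of $\Omega$ is needed here. Write $y=(y_1,y')$. By a partition of
unity and a rotation, we may assume that $\Omega$ is supported where
$|y'|<y_1/4$. The function $W(u)=\Omega(1,u)$ on $\R^{n-1}$ is then supported in
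$|u|<\frac14$, and $\|W\|_{H^{-\sigma}(\R^{n-1})}\lesssim\|\Omega\|_{H^{-\sigma}}$.
By \eqref{amp}, we may replace $K$ by the kernel that acts on a test function $g$
as
\[
\iint W(u)\prod_{l=1}^{n-1}\chi(u_l)\,\psi(t)\,g(t,tu)\,du\,dt .
\]

We split $W$ by partitioning the frequency space. One piece has
$|\tau|_\infty<1$. It is pointwise $O(\|W\|_{H^{-\sigma}})$, so it is handled by
$M$. The other pieces $W_{\la,i,\pm}$ have
$\pm\tau_i=|\tau|_\infty\in[\la,2\la)$, where $\la=1,2,4,\dots$ and
$1\le i\le n-1$. For such a piece, freeze all coordinates of $u$ except $u_i$. The
points $(t,tu)$ then lie in a fixed two-dimensional subspace. The corresponding
maximal operator acts on the translates of this subspace, and in linear
coordinates it is the operator of Lemma \ref{lem6}. Choose
$\sigma<\sigma_1<\sigma(p)$. By Fubini's theorem, followed by the inequalities of
Minkowski and Cauchy--Schwarz in the frozen coordinates, this piece contributes
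at most a multiple of
\[
\la^{-\sigma_1}\|W_{\la,i,\pm}\|_2\lesssim\la^{\sigma-\sigma_1}\|W\|_{H^{-\sigma}} .
\]
Summing over $\la$ proves \eqref{ndim}.

Finally, let $\theta_j$ be the inverse Fourier transform of
$a_j^\zeta(\zeta+\cdot)$, and let $f^\zeta(x)=e(-\zeta\cdot x)f(x)$. Then
\[
|\Delta_j^\zeta f|\le\sum_i|\theta_j*K_i*f^\zeta| .
\]
Each term is $O(M(\cn_Kf))$. Moreover, $K_i$ and $\theta_j$ both have integral
zero. With $h=\max(i,j)$, the usual almost orthogonality estimate gives
\[
|\theta_j*K_i(y)|\lesssim2^{-|i-j|}\|\Omega\|_{C^1}\,2^{-hn}(1+2^{-h}|y|)^{-n-1}.
\]
We use the first bound for $|i-j|\le L$ and the second for the other $i$. Thus
\[
\cg_mf\lesssim L\,M(\cn_Kf)+2^{-L}\|\Omega\|_{C^1}Mf,
\]
and Lemma \ref{lem3} follows from \eqref{ndim}.

\section{Proof of Claim 1}

We may assume that $|h|\lesssim1$ and $\ve<1$. Put
\[
t=y_1,\quad t'=y_1-h_1,\quad u=\frac{y_2}t,\quad v=\frac{y_2-h_2}{t'},\quad
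d(u)=h_2-uh_1 .
\]
On the support of the integrand, $t,t'\in(\frac18,4)$ and $u,v\in(-2,3)$. A direct
computation gives
\begin{equation}\label{uv}
u-v=\frac{d(u)}{t'}=\frac{d(v)}t .
\end{equation}
The set $U(\delta)=\{u\in[-3,4]:|d(u)|\le\delta\}$ is an interval of length
$O(\delta/|h|)$. This is clear if $|h_1|\ge|h|/10$, and otherwise $|d|\ge|h|/2$ on
$[-3,4]$. By \eqref{w},
\begin{equation}\label{U}
\int_{U(\delta)}|w|^2\lesssim(\delta/|h|)^{1/2}.
\end{equation}

Let $\delta_0=\la^{\ve-1}$. We insert a smooth dyadic partition of unity in
$d(u)$. One piece has $|d(u)|\le2\delta_0$. Each of the other $O(\log2\la)$ pieces
has $|d(u)|\approx\delta$ for some $\delta_0\le\delta\lesssim1$. On the first
piece, \eqref{uv} gives $u,v\in U(64\delta_0)$. By the Cauchy--Schwarz inequality
and \eqref{U}, it contributes $O(\la^{\ve/2}(\la|h|)^{-1/2})$. It remains to show
that each other piece contributes $O((\la|h|)^{-1/2})$.

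Fix such a piece. On it, $|d(u)|\approx|d(v)|\approx|u-v|\approx\delta$. We use
smooth partitions of unity to localize $u$ and $v$ to intervals $I$ and $I'$ of
length $c\delta$, where $c$ is a small absolute constant. The pairs that
contribute satisfy $I,I'\subset U(C\delta)$, and each interval occurs in $O(1)$
pairs. Fix one pair and a point $u_*\in I$. Write $u=u_*+\delta a$ and
$v=u_*+\delta b$, and introduce the affine functions
\[
Q(a)=\delta^{-1}d(u_*+\delta a),\qquad A(a)=\eta_1+\eta_2(u_*+\delta a).
\]
The coefficients of $Q$ are $O(1)$. By \eqref{uv},
\[
t=\frac{Q(b)}{a-b},\qquad t'=\frac{Q(a)}{a-b},\qquad
dy=\delta\,\frac{|t\,Q(a)|}{(a-b)^2}\,da\,db .
\]
The point $(a,b)$ ranges over a square of side $c$. If $c$ is small, then on the
whole square
\[
|a|+|b|\lesssim1,\qquad|a-b|\approx|Q(a)|\approx|Q(b)|\approx1,\qquad Q(a)Q(b)>0 .
\]
The contribution of our pair is therefore
\begin{equation}\label{piece}
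\delta\iint w(u_*+\delta a)\,\overline{w(u_*+\delta b)}\,e(\Phi(a,b))\,z(a,b)\,da\,db,
\qquad\Phi(a,b)=\frac{A(a)Q(b)}{a-b},
\end{equation}
where $z$ is supported in the square and has bounded derivatives of every order.
Since $A$ and $Q$ are affine,
\begin{gather*}
\partial_a\Phi=-\frac{A(b)Q(b)}{(a-b)^2},\qquad
\partial_b\Phi=\frac{A(a)Q(a)}{(a-b)^2},\\
\partial_a\partial_b\Phi=-\frac{A(a)Q(b)+A(b)Q(a)}{(a-b)^3}.
\end{gather*}
Let $(a_0,b_0)$ be the center of the square and $\Gamma=|A(a_0)|+|A(b_0)|$. The
coefficients of $A$, and hence the derivatives of $\Phi$, are $O(\Gamma)$ with
constants independent of $c$. Put $X=A(a_0)Q(b_0)$ and $Y=A(b_0)Q(a_0)$, so that
$|X|+|Y|\approx\Gamma$. The function $a\mapsto w(u_*+\delta a)$ is a superposition
of characters $e(\tau a)$ with $\la\delta/8\le\tau\le\la\delta$. We distinguish
three cases, using a small absolute constant $c_1$.

\smallskip
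\emph{Case 1: $\Gamma\le c_1\la\delta$.} Then
$\tau+\partial_a\Phi\gtrsim\la\delta$ for all these $\tau$.

\smallskip
\emph{Case 2: $\Gamma>c_1\la\delta$ and $|X+Y|<\frac12(|X|+|Y|)$.} Then $X$ and $Y$
have opposite signs, and both have size $\approx\Gamma$. Since $Q(a_0)Q(b_0)>0$,
one of the numbers $A(b_0)Q(b_0)$ and $A(a_0)Q(a_0)$ is negative and of size
$\approx\Gamma$. For small $c$, it follows that throughout the square either
$\tau+\partial_a\Phi\gtrsim\Gamma$ for all $\tau>0$, or
$\tau-\partial_b\Phi\gtrsim\Gamma$ for all $\tau>0$. This is where we use that $w$
has only positive frequencies.

\smallskip
In Cases 1 and 2 we expand one of the two copies of $w$ in \eqref{piece} as a
Fourier integral, and we integrate by parts repeatedly in the corresponding
variable. Since $\la\delta\ge\la^\ve$, we obtain
$O(\|\wh w\|_1\|w\|_\infty(\la\delta)^{-N})$ for any $N$, which is $O(\la^{-10})$
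for large $N$. There are $O(\la)$ pairs, so these cases are negligible.

\smallskip
\emph{Case 3: $\Gamma>c_1\la\delta$ and $|X+Y|\ge\frac12(|X|+|Y|)$.} For small $c$
we have $|\partial_a\partial_b\Phi|\gtrsim\Gamma$ on the square. By H\"ormander's
theorem \cite{Ho}, the operator with kernel $e(\Phi)z$ has $L^2$ norm
$O(\Gamma^{-1/2})$. So \eqref{piece} is at most a multiple of
\[
(\la\delta)^{-1/2}\|w\|_{L^2(I)}\|w\|_{L^2(I')} .
\]
Summing over the pairs and using \eqref{U}, we obtain
$O((\la\delta)^{-1/2}(\delta/|h|)^{1/2})=O((\la|h|)^{-1/2})$. This proves the
claim, and it completes the proof of Theorem \ref{thm1}(a).

\section{An Application}

We now obtain the sharp form of Sj\"olin's theorem in the Sobolev scale.

\begin{theorem}\label{thm2}
Let $n\ge2$ and $1<p<\infty$.
\begin{enumerate}
\item[(a)] If $s>s(p)$, then $\|\cc_mf\|_p\le C\|m\|_{H^s(\sph)}\|f\|_p$ for all
$m\in H^s(\sph)$ and all Schwartz functions $f$.
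\item[(b)] If $p\ge2$, there is $m\in H^{s(p)}(\sph)$ such that $\cc_m$ is not of
weak type $(p,p)$.
\end{enumerate}
\end{theorem}

In terms of the kernel $\Omega(y/|y|)|y|^{-n}$, the $L^2$ estimate holds for all
distributions $\Omega\in H^{-\sigma}(\sph)$ of mean zero if and only if
$\sigma<\frac14$. Part (a) follows from Theorem \ref{thm1}(a) and the next lemma,
which is the averaging argument of \cite{LT,PT}.

\begin{lemma}\label{lem7}
Let $s>\frac{n-1}2$ and $1<p<\infty$, and let $X$ be $L^p$ or $L^{p,\infty}$. If
$\|B_m^*f\|_X\lesssim\|m\|_{H^s}\|f\|_p$ for all $m\in H^s$ and all Schwartz
functions $f$, then the same estimate holds for $\cc_m$.
\end{lemma}

\begin{proof}
Let $\eta\in\rn$ and $\kappa\in[0,1]$. The operator with symbol
\[
m(\xi-\zeta)\sum_ja_j^{2^\kappa(\zeta+\eta)}\big(2^\kappa(\xi+\eta)\big)
\]
is $B_{2^\kappa(\zeta+\eta)}$, conjugated by a modulation and a dilation that do
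not depend on $\zeta$. The $j$-th term of the sum is periodic in $\eta$. Its mean
value is $b_0(2^{j+\kappa}(\xi-\zeta))$, where
\[
b_0(z)=\int_{\om_{(r)}}\wh\phi\big(z+t-c(\om_{(1)})\big)^2\,dt,\qquad\om=[0,1)^n .
\]
Average over $\kappa\in[0,1]$ and $\eta\in[-R,R]^n$, and let $R\to\infty$. The
symbols converge boundedly, for $\xi\ne\zeta$, to $(mb)(\xi-\zeta)$, where
$b(z)=\int_\R b_0(2^\kappa z)\,d\kappa$. Since $X$ is normable, Fatou's lemma and
Minkowski's inequality give $\|\cc_{mb}f\|_X\lesssim\|m\|_{H^s}\|f\|_p$.

The function $b$ is smooth on the sphere, nonnegative, and not identically zero.
Choose finitely many rotations $O_i$ such that $\widetilde b=\sum_ib\circ O_i$ is
positive. Then $m=\sum_i(m/\widetilde b)\,(b\circ O_i)$, and the lemma follows by
rotation invariance.
\end{proof}

\section{Sharpness}

Let $p\ge2$ and $\sigma=\sigma(p)$. We show that the inequality
\begin{equation}\label{false}
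\|\cc_mf\|_{L^{p,\infty}}\lesssim\|m\|_{H^{n/2-\sigma}}\|f\|_p
\end{equation}
is false. By Lemma \ref{lem7}, it is then false for $B^*_m$ as well. For either
operator, the weak type norm is comparable to a supremum of continuous seminorms
of $m\in H^{s(p)}$. The uniform boundedness principle therefore gives part (b) of
Theorems \ref{thm1} and \ref{thm2}.

Suppose that \eqref{false} holds. We first pass to the plane. If $n>2$, the trace
theorem extends each $m_0\in H^{1-\sigma}(S^1)$ to some
$m\in H^{n/2-\sigma}(\sph)$ with $\|m\|_{H^{n/2-\sigma}}\lesssim
\|m_0\|_{H^{1-\sigma}}$. Write $x=(x',x'')\in\R^2\times\R^{n-2}$, and let
$f_\ve(x)=f_0(x')g(\ve x'')$ with $f_0$ and $g$ Schwartz. Taking
$\zeta=(\zeta',0)$ and using dominated convergence in the Fourier integral, we get
\[
\cc_{m_0}f_0(x')\,|g(x'')|\le\liminf_{\ve\to0}\cc_mf_\ve(x',x''/\ve).
\]
So \eqref{false} holds with $n=2$. Let $\Omega$ be a trigonometric polynomial of
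mean zero, and let $K(y)=\Omega(y/|y|)|y|^{-2}$. By \eqref{mOm} and a reflection,
the operator
\[
\cc f(x)=\sup_\zeta\Big|\mathrm{p.v.}\int_{\R^2}K(y)e(\zeta\cdot y)f(x+y)\,dy\Big|
\]
satisfies
\begin{equation}\label{false2}
\|\cc f\|_{L^{p,\infty}}\lesssim\|\Omega\|_{H^{-\sigma}}\|f\|_p .
\end{equation}

\smallskip
\emph{The case $2\le p\le8$, where $\sigma=\frac14$.} Identify $\R^2$ with
$\mathbb C$, and let $\cl=2\Z[i]$. Put
\[
\gamma_a(y)=\exp\big(\pi\bar ay-\tfrac\pi2|a|^2-\tfrac\pi2|y|^2\big),\qquad
f_R=\sum_{a\in\cl,\ |a|\le R}\gamma_a .
\]
Since $|\gamma_a(y)|=e^{-\pi|y-a|^2/2}$, we have $\|f_R\|_p\lesssim R^{2/p}$ for
$R\ge1$. For $a,c\in\cl$, a direct computation gives
\begin{equation}\label{mag}
\gamma_a(c+y)=e^{i\pi\operatorname{Im}(\bar cy)}\gamma_{a-c}(y).
\end{equation}
Hence $f_R(c+y)=e^{i\pi\operatorname{Im}(\bar cy)}g_{R,c}(y)$, where
\[
g_{R,c}(y)=\sum_{|a|\le R}\gamma_{a-c}(y)=G_{R,c}(y)e^{-\pi|y|^2/2}
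\]
and $G_{R,c}$ is entire.

Let $\Omega(e^{i\theta})=\sum_{k=1}^{k_0}\Omega_ke^{-ik\theta}$, and write
$\lng K,g\rng=\mathrm{p.v.}\int Kg$. At the point $x=c+b$, with $c\in\cl$ and
$|b|\le\frac12$, we choose $\zeta$ so that
$e(\zeta\cdot y)=e^{i\pi\operatorname{Im}((\bar b-\bar c)y)}$. This gives
\[
\cc f_R(c+b)\ge e^{-\pi|b|^2/2}\,
\Big|\big\lng K,\;G_{R,c}(y+b)\,e^{-\pi b\bar y}\,e^{-\pi|y|^2/2}\big\rng\Big| .
\]
The pairing on the right is holomorphic in $b$. By the mean value property,
\[
\int_{|b|\le1/2}\cc f_R(c+b)\,db\gtrsim|\lng K,g_{R,c}\rng| .
\]
We sum over $c\in\cl$ with $|c|\le R/2$. The discs involved are disjoint and have
total area $O(R^2)$, so \eqref{false2} gives
\begin{equation}\label{avg}
R^{-2}\sum_{|c|\le R/2}|\lng K,g_{R,c}\rng|\lesssim\|\Omega\|_{H^{-1/4}} .
\end{equation}

In polar coordinates we find
\[
\lng K,y^ke^{-\pi|y|^2/2}\rng=\pi\,\Omega_k\,\Gamma(k/2)(2/\pi)^{k/2},
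\qquad1\le k\le k_0,
\]
where $\Gamma$ is the Gamma function. The pairing vanishes for all other $k\ge0$.
Thus $\lng K,\gamma_a\rng$ is $e^{-\pi|a|^2/2}$ times a polynomial in $\bar a$. It
follows that $\lng K,g_{R,c}\rng\to\sum_{a\in\cl}\lng K,\gamma_a\rng$ as
$R\to\infty$, uniformly for $|c|\le R/2$. Define the entire function
$G(y)=\sum_{k\ge0}d_ky^k$ by
\[
G(y)e^{-\pi|y|^2/2}=\sum_{a\in\cl}\gamma_a(y).
\]
In the limit, \eqref{avg} becomes
\[
\Big|\sum_{k=1}^{k_0}\Omega_kd_k\Gamma(k/2)(2/\pi)^{k/2}\Big|\lesssim
\Big(\sum_{k=1}^{k_0}k^{-1/2}|\Omega_k|^2\Big)^{1/2},
\]
with a constant independent of $k_0$ and of the $\Omega_k$. By Stirling's formula,
$k^{1/2}2^k\Gamma(k/2)^2\approx\Gamma(k)$. So duality gives
$\sum_{k\ge1}|d_k|^2\Gamma(k)\pi^{-k}<\infty$. On the other hand,
\[
\pi\sum_{k\ge1}|d_k|^2\Gamma(k)\pi^{-k}=
\int_{\mathbb C}|G(y)-d_0|^2e^{-\pi|y|^2}\frac{dy}{|y|^2}.
\]
The function $|G(y)|e^{-\pi|y|^2/2}$ is continuous and positive at $0$, and it is
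$\cl$-periodic by \eqref{mag}. The integral therefore diverges at infinity, which
is a contradiction. This argument in fact rules out $\sigma=\frac14$ for every
$1<p<\infty$.

\smallskip
\emph{The case $p>8$, where $\sigma=\frac2p$.} Here the frequency $\zeta=0$ is
enough. Let $g\in C_c^\infty(\R^2)$ be radial, supported in the unit disc, and of
integral $1$. By \eqref{false2} and duality,
$\|K*g\|_{p'}\lesssim\|\Omega\|_{H^{-2/p}}$. Take
\[
\Omega(e^{i\theta})=\sum_{l=1}^{l_0}2^{2l/p}e^{i2^l\theta},\qquad\text{so that}\qquad
\|\Omega\|_{H^{-2/p}}\approx l_0^{1/2}.
\]
In polar coordinates $(t,\theta)$, the convolution of $g$ with
$\mathrm{p.v.}\,e^{ik\theta}t^{-2}$ has the form $e^{ik\theta}h_k(t)$. The mean
value theorem gives $h_k(t)=t^{-2}+O(kt^{-3})$ for $t\ge2$. Hence, for a large
constant $C$ and $C2^l\le t<C2^{l+1}$, the $2^l$-th Fourier coefficient of $K*g$ on
the circle of radius $t$ has modulus $\gtrsim2^{2l/p}t^{-2}$. Consequently
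\[
\|K*g\|_{p'}^{p'}\gtrsim\sum_{l=1}^{l_0}2^{2lp'/p}\,2^{l(2-2p')}=l_0 .
\]
Thus $l_0^{1/p'}\lesssim l_0^{1/2}$ for all $l_0$, which is impossible because
$p'<2$. This completes the proofs of Theorems \ref{thm1} and \ref{thm2}.

\end{document}
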